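\documentclass[12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\avg}{\operatornamewithlimits{avg}}
\newcommand{\eps}{\varepsilon}
\newcommand{\runin}[1]{\bigskip\noindent{\bf #1}\par\nobreak}

\begin{document}

\begin{abstract}
We ask for which Banach spaces $Y$ the almost everywhere differentiability
of Lipschitz maps $X\to Y$ forces the metric measure space $X$ to be
covered by pieces of spaces with a Poincar\'e inequality. We answer this
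for all $Y$ with the Radon-Nikodym Property when $X$ has analytic
dimension one, and for all Banach lattices with that property in every
dimension. The answer depends on the dimension: $\ell_1$ forces a
Poincar\'e inequality in dimension one, but not in dimension two.
\end{abstract}

\title[Targets which detect the Poincar\'e inequality]
{Banach space targets which detect the Poincar\'e inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Throughout, a {\em metric measure space} $(X,d,\mu)$ is a complete
separable metric space with a Borel measure which is finite on balls.
Balls are closed, and $\avg$ denotes an average. We call $X$ a
{\em PI space} if $\mu$ is doubling and there are $p,\tau,\lambda\ge1$
such that
$$
\avg_{B(x,r)}\Big|f-\avg_{B(x,r)}f\Big|
\le\tau r\Big(\avg_{B(x,\lambda r)}g^p\Big)^{1/p}
$$
for all balls, all continuous $f$, and all upper gradients $g$ of $f$.
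For a map $f$ into a Banach space, $\Lip f(x)$ and $\lip f(x)$ are the
upper and lower limits, as $r\to0$, of
$r^{-1}\sup_{x'\in B(x,r)}\|f(x')-f(x)\|$.

Let $Y$ be a nonzero real Banach space.

\begin{definition}
$X$ is a {\em $Y$-differentiability space} if it is covered, up to a null
set, by countably many {\em charts} $(U,\varphi)$, with $U\subset X$
Borel, $\varphi:X\to\R^k$ Lipschitz and $k\ge1$, having the following
property. For every Lipschitz map $f:X\to Y$ and almost every $x\in U$,
there is a unique $Df(x)\in\Hom(\R^k,Y)$ with
$$
f(x')=f(x)+Df(x)\big(\varphi(x')-\varphi(x)\big)+o(d(x',x))\,.
$$
If all charts have the same $k$, then $X$ has {\em analytic dimension} $k$.
When $Y=\R$ we speak of a {\em differentiability space}.
\end{definition}

Cheeger \cite{Che99} proved that PI spaces are differentiability spaces.
Cheeger and Kleiner \cite{CK09} proved that they are
$Y$-differentiability spaces for every $Y$ with the Radon-Nikodym Property
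(RNP), that is, for every $Y$ such that Lipschitz maps $\R\to Y$ are
differentiable almost everywhere.

The second theorem has a converse. Call $X$ {\em PI rectifiable} if, up
to a null set, it is a countable union of sets, each of which is carried
onto a subset of a PI space by a bi-Lipschitz map preserving null sets in
both directions. By work of Bate--Li \cite{BL18} and Eriksson-Bique
\cite{EB19}, a space which is a $Y$-differentiability space for
{\em every} $Y$ with the RNP is PI rectifiable. The first theorem has no
such converse. Schioppa \cite{Sch16a} found an $\ell_2$-differentiability
space which is {\em purely PI unrectifiable}: it has no PI rectifiable
subset of positive measure. Bate and Wald \cite{BW25} asked for which
targets such examples exist. The case of $\ell_1$ goes back to
\cite[(Q2)]{Sch16a}.

We say that $Y$ {\em detects the Poincar\'e inequality in dimension $k$}
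if every $Y$-differentiability space of analytic dimension $k$ is PI
rectifiable. Our main theorem is as follows.

\begin{theorem}
\label{main}
Let $Y$ be a nonzero Banach space with the RNP.
\begin{enumerate}
\item $Y$ detects the Poincar\'e inequality in dimension $1$ if and only
if it is not superreflexive.
\item If $Y$ does not have finite cotype, then it detects the Poincar\'e
inequality in every dimension.
\item If $Y$ is isomorphic to a subspace of a Banach lattice of finite
cotype, or of the predual of a von Neumann algebra, then for each $k\ge2$
there is a compact, purely PI unrectifiable $Y$-differentiability space of
analytic dimension $k$.
\end{enumerate}
\end{theorem}

In particular, a Banach lattice with the RNP detects the Poincar\'e
inequality in a given dimension $k\ge2$ exactly when it does not have
finite cotype. The space $\ell_1$ and the trace class detect it in
dimension $1$ and in no other dimension.

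Once the growth of the measure is bounded, one uniformly convex target is
enough. Say that $\mu$ has {\em exponent at most $Q$} at $x$ if there are
$C_0,r_0>0$ such that
\begin{equation}
\label{exponent}
\mu(B(x,R))\le C_0(R/r)^Q\mu(B(x,r))\,,\qquad 0<r\le R\le r_0\,.
\end{equation}

\begin{theorem}
\label{lq}
Let $X$ be an $\ell_q$-differentiability space, $1<q<\infty$. If at almost
every point $\mu$ has exponent at most $Q$ for some $Q<q$, then every
Lipschitz map from $X$ to a Banach space with the RNP is differentiable
almost everywhere, and $X$ is PI rectifiable.
\end{theorem}

The threshold is sharp: for $2\le q<Q$ there are Ahlfors $Q$-regular,
purely PI unrectifiable $\ell_q$-differentiability spaces
\cite[Theorem 1.1]{BW25}.

We do not obtain a classification of all targets in dimensions $k\ge2$.
We prove a sufficient condition for detection and a sufficient condition
for its failure, and we do not know whether every Banach space satisfies
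one of them when $k\ge2$.

\runin{Discussion of the proof.}

Both conditions concern rank one perturbations $A+\theta\otimes v$ of a
linear map $A:\R^k\to Y$, where $v\in Y$ is fixed and $\theta$ ranges over
{\em all} covectors in a ball. This is how a derivative changes when one
adds a bump function times $v$.

Suppose that such perturbations can be repeated many times inside a
bounded set. If some RNP-valued map on $X$ fails to be differentiable,
then $X$ carries many bump functions which have a small derivative, but a
definite oscillation on a small ball. We add enough of them for a definite
fraction of the points to lie in one of the small balls, and choose the
vectors $v$ so that the derivative of the sum stays small. This produces a
nondifferentiable map into $Y$.

Suppose instead that each such perturbation increases, on average, a
convex function of $A$. We build a space from unions of $k$-planes in
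$\R^k\times\R^D$, one union for each of a sequence of scales. The slopes
of the planes are rank one maps. A Lipschitz map which varies in the
$\R^D$ directions therefore increases the convex function, and its
vertical derivatives at the different scales have summable $q$-th moments.
When $D>q$, Hardy's inequality shows that the map does not notice certain
shortcuts in $\R^D$. These shortcuts destroy PI rectifiability.

\runin{Relation with previous work.}

The ``only if'' half of Theorem \ref{main}(1) is due to Bate and Wald
\cite{BW25}, who also showed that nonsuperreflexive targets fail on their
particular examples. Our contribution there is the converse, for arbitrary
spaces. Part (2) is close to the argument of \cite{BL18}, which uses sums
of the spaces $\ell_\infty^n$. Part (3) and Theorem \ref{lq} appear to be
new.

Several ideas are borrowed. Sums of functions at separated scales are used
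to produce nondifferentiability in \cite{Bat15,BL18}. The weak derivative
in Section \ref{secweak} is the one from \cite{CK09}. Shortcuts were
introduced by Le Donne, Li and Rajala \cite{LLR17}, and the strategy of
adding shortcuts which a quantitative estimate renders invisible comes
from \cite{Sch16a,BW25}. Our use of James' theorem follows Johnson and
Schechtman \cite{JS09}. That $L^1$ is more rigid with respect to two
horizontal directions than one is familiar from \cite{CK10,LS11}.

\section{Bushes and convexity}
\label{secbanach}

For $\theta\in(\R^k)^*$ and $v\in Y$, let $\theta\otimes v$ be the map
$a\mapsto\theta(a)v$. Let $e_1^*,\ldots,e_k^*$ be the coordinate
covectors.

\begin{definition}
A {\em $k$-bush of height $N$} in $Y$ is a sequence of subsets
$\K_0=\{0\},\K_1,\ldots,\K_N$ of $\Hom(\R^k,Y)$ such that for each
$A\in\K_{j-1}$ there is a unit vector $v\in Y$ with
$$
A+\theta\otimes v\in\K_j\qquad\text{whenever }|\theta|\le1\,.
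$$
Its {\em size} is the supremum of the norms of its elements. Let
$b_N(Y,k)\ge1$ be the infimum of the sizes of such bushes.
\end{definition}

\begin{definition}
$Y$ is {\em $k$-convex with exponent $q$}, $1<q<\infty$, if there are
$c>0$ and a convex function $\Phi:\Hom(\R^k,Y)\to\R$, bounded on bounded
sets, such that for all $A$ and $v$,
\begin{equation}
\label{convex}
\frac1{2k}\sum_{j=1}^k\big(\Phi(A+e_j^*\otimes v)+\Phi(A-e_j^*\otimes v)\big)
\ge\Phi(A)+c\|v\|^q\,.
\end{equation}
\end{definition}

This property passes to subspaces and to isomorphic spaces. It also passes
from $k$ to any larger integer, by ignoring the extra coordinates. The
real line has it for all $k$, with exponent $2$.

The rest of the paper is devoted to the next two theorems.

\begin{theorem}
\label{positive}
Let $(U,\varphi)$ be a $k$-dimensional chart of a $Y$-differentiability
space $X$, and let $\mu$ have exponent at most $Q$ at every point of $U$.
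If
\begin{equation}
\label{growth}
\liminf_{N\to\infty}N^{-1/Q}\,b_N(Y,k)=0\,,
\end{equation}
then every Lipschitz map from $X$ to a Banach space with the RNP is
differentiable at almost every point of $U$.
\end{theorem}

\begin{theorem}
\label{negative}
For all integers $k\ge1$ and $D\ge3$ there is a compact, purely PI
unrectifiable space which is a $Y$-differentiability space of analytic
dimension $k$ for every $Y$ which has the RNP and is $k$-convex with
exponent $q<D$.
\end{theorem}

\begin{lemma}
\label{bushes}
We have $b_N(\ell_q,k)\le N^{1/q}$. If $Y$ does not have finite cotype,
then $b_N(Y,k)\le2$. If $Y$ is not superreflexive, then $b_N(Y,1)\le16$.
\end{lemma}

\begin{proof}
Given unit vectors $v_1,\ldots,v_N$, the sets
$\K_j=\{\sum_{i\le j}\theta_i\otimes v_i:|\theta_i|\le1\}$ form a bush. In
$\ell_q$ use the standard basis. If $Y$ does not have finite cotype, then
by the Maurey--Pisier theorem \cite{MP76} we can arrange that
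$\|\sum a_iv_i\|\le2\max|a_i|$.

Let $Y$ be nonsuperreflexive, and put $M=2^{N+2}$. By James' theorem
\cite{Jam72}, there are $x_1,\ldots,x_M\in Y$ and
$x_1^*,\ldots,x_M^*\in Y^*$, all of norm at most $1$, with
$x_i^*(x_j)=\frac12$ for $i\le j$ and $x_i^*(x_j)=0$ for $i>j$. Define a
contraction $T:L^1[0,1]\to Y$ by
$Tg=\sum_j\big(\int_{(j-1)/M}^{j/M}g\big)x_j$, and put
$$
\K_j=\{8T(p-1):p\text{ is a probability density, }p\le2^j\}\,.
$$
Let $p\le2^{j-1}$ be a probability density with median $m$, and let
$g(t)=p(t)\operatorname{sign}(t-m)$. For $|\theta|\le1$, the function
$p+\theta g$ is a probability density bounded by $2^j$. If
$(i-1)/M\le m\le i/M$, then
$x_i^*(Tg)\ge\frac12(\frac12-2^N/M)=\frac18$. So $v=Tg/\|Tg\|$ has the
required property.
\end{proof}

\begin{lemma}
\label{convexspaces}
Superreflexive spaces are $1$-convex. Banach lattices of finite cotype
and preduals of von Neumann algebras are $2$-convex.
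\end{lemma}

\begin{proof}
By Pisier's theorem \cite{Pis75}, a superreflexive space has an equivalent
norm for which $\Phi=\|\cdot\|^q$ satisfies (\ref{convex}) with $k=1$, for
some $q$.

There is $c>0$ such that for $z\in\mathbb C$ and $v\in\R$,
\begin{equation}
\label{scalar}
\frac14\sum_{m=0}^3|z+i^mv|\ge(|z|^2+cv^2)^{1/2}\,.
\end{equation}
Indeed, we may assume $|z|^2+v^2=1$. The left side exceeds $|z|$ when
$v\ne0$, and equals $|z|+v^2/(4|z|)+O(|v|^3)$ as $v\to0$.

A lattice of finite cotype is $q$-concave for some $q\ge2$, and can be
renormed so that the concavity constant is $1$
\cite[Sections 1.d, 1.f]{LT79}. Put
$|A|=(|Ae_1|^2+|Ae_2|^2)^{1/2}\in Y$ and $\Phi(A)=\|\,|A|\,\|^q$. By the
functional calculus in lattices, (\ref{scalar}) shows that the mean of the
four elements $|A\pm e_j^*\otimes v|$ dominates
$(|A|^q+c^{q/2}|v|^q)^{1/q}$. Convexity of $\|\cdot\|^q$ and
$q$-concavity now give (\ref{convex}).

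In the predual of a von Neumann algebra one has Haagerup's inequality
$\avg_t\|z+e^{it}w\|^2\ge\|z\|^2+\frac12\|w\|^2$; see
\cite[Section 4]{DGT84}. A complex number $\zeta$ with $|\zeta|=\frac12$
is the barycenter of the points $i^m$ with the weights
$\frac14(1+2\operatorname{Re}(\bar\zeta i^m))\ge0$, and each weight has
mean $\frac14$ as $\zeta$ runs over the circle. Hence
$$
\frac14\sum_{m=0}^3\|z+i^mv\|^2\ge\avg_t\|z+\tfrac12e^{it}v\|^2
\ge\|z\|^2+\tfrac18\|v\|^2\,,
$$
and we may take $\Phi(A)=\|Ae_1+iAe_2\|^2$.
\end{proof}

\runin{The proofs of Theorems \ref{main} and \ref{lq}, assuming Theorems
\ref{positive} and \ref{negative}.}

In a differentiability space, $\mu$ has a finite exponent at almost every
point; see (D1) below. We may therefore subdivide the charts so that each
has a single bound $Q$ for the exponent, with $Q<q$ in the case of Theorem
\ref{lq}. Lemma \ref{bushes} gives (\ref{growth}) in the situation of
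Theorem \ref{lq}, of Theorem \ref{main}(2), and of the ``if'' half of
Theorem \ref{main}(1). So all Lipschitz maps into spaces with the RNP are
differentiable almost everywhere, and $X$ is PI rectifiable by
\cite{BL18,EB19}. The remaining assertions follow from Lemma
\ref{convexspaces} and Theorem \ref{negative}, with $D$ large.
\qed

\section{Weak derivatives}
\label{secweak}

We will use the following facts about a differentiability space $X$.

\begin{enumerate}
\item[(D1)] If $E\subset X$ is measurable, then
$\dist(x',E)=o(d(x',x))$ as $x'\to x$, for almost every $x\in E$. Also
$\limsup_{r\to0}\mu(B(x,2r))/\mu(B(x,r))<\infty$ almost everywhere
\cite{BS13}. For any measure with the latter property, the Vitali covering
theorem and the Lebesgue differentiation theorem hold
\cite[Section 3.4]{HKST}.
\item[(D2)] If $X$ is a $Y$-differentiability space, then any charts for
real valued functions serve for $Y$-valued maps. A compact subset of $X$,
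with the restricted measure and charts, is again a $Y$-differentiability
space \cite[Lemma 2.10]{BL18}, \cite[Section 2]{BW25}.
\item[(D3)] $\Lip f=\lip f$ almost everywhere, for every real valued
Lipschitz function $f$ \cite{Sch16b,CKS16}.
\item[(D4)] Let $(U,\varphi)$ be a $k$-dimensional chart, and let $F$ be
a Lipschitz map into a space with the RNP. For almost every $x\in U$ there
are Lipschitz maps $\gamma_1,\ldots,\gamma_k$ into $X$, defined on compact
subsets of $\R$ which have $0$ as a density point, such that
$\gamma_j(0)=x$, the derivatives $(F\circ\gamma_j)'(0)$ exist, and the
vectors $(\varphi\circ\gamma_j)'(0)$ exist and form a basis of $\R^k$.
This follows from the existence of $k$ independent Alberti representations
\cite{Bat15}; see also \cite{BL18}.
\end{enumerate}

The next lemma extracts from a nondifferentiable map a supply of real
valued functions which oscillate without having a derivative of
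comparable size.

\begin{lemma}
\label{weakspots}
Let $(U,\varphi)$ be a chart on which $\mu$ has exponent at most $Q$.
Suppose that a Lipschitz map $F:X\to V$, where $V$ has the RNP, is not
differentiable almost everywhere on $U$. Then, after multiplying $\varphi$
by a constant, there are a compact set $S\subset U$ of positive measure
and constants $\delta\in(0,1]$, $C_0$, $r_0$ such that:
\begin{enumerate}
\item[(a)] For all $x\in S$, (\ref{exponent}) holds, and
$|\theta|\le\Lip(\theta\circ\varphi)(x)$ for all $\theta\in(\R^k)^*$.
\item[(b)] For almost every $x\in S$, and all $\Lambda\ge1$, $\eps>0$,
there are $y\in S$ with $0<r=d(x,y)<\eps$, and a $1$-Lipschitz function
$f:X\to\R$, such that
$$
|f(y)-f(x)|\ge\delta r\,,\qquad
\int_{S\cap B(x,\Lambda r)}\Lip f\,d\mu\le\eps\,\mu(B(x,r))\,.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $V$ is separable. Let $\{v_i^*\}$ be a countable
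norming set of unit functionals. With the notation of (D4), define
$A(x)\in\Hom(\R^k,V)$ by
$A(x)(\varphi\circ\gamma_j)'(0)=(F\circ\gamma_j)'(0)$. By the chain rule,
$v_i^*\circ A=D(v_i^*\circ F)$ almost everywhere on $U$. Hence $A$ is
strongly measurable, by Pettis' theorem.

Put $F_x=F-A(x)\circ\varphi$. By assumption, $\Lip F_x(x)>0$ on a set of
positive measure. Uniqueness of derivatives implies that
$\min_{|\theta|=1}\Lip(\theta\circ\varphi)>0$ almost everywhere on $U$. So
we can choose $S$, $\delta$ and $L$, and rescale $\varphi$, so that (a)
holds, $A$ is bounded on $S$, and for $x\in S$ the map $F_x$ is
$L$-Lipschitz with $\Lip F_x(x)>\delta L$.

Let $x\in S$ be a Lebesgue point of $A|_S$ at which the first assertion of
(D1) holds for $S$. There are points $y\in S$ arbitrarily close to $x$
with $\|F_x(y)-F_x(x)\|>\delta L\,d(x,y)$. For each of them, a suitable
$f=L^{-1}v_i^*\circ F_x$ satisfies the first inequality in (b). At almost
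every $z\in S$, the number $\Lip f(z)$ is at most a fixed multiple of
$\|A(z)-A(x)\|$. By (\ref{exponent}), the second inequality holds once $y$
is close enough to $x$.
\end{proof}

\section{Sums of bump functions}

In this section we prove Theorem \ref{positive}. Suppose that its
conclusion fails, and take $S$, $\delta$, $C_0$, $r_0$ from Lemma
\ref{weakspots}. Put $\beta=\delta/20$, and let $M$ be a Lipschitz
constant for $\varphi$. We will find a compact set $K\subset S$ and a
Lipschitz map $F:K\to Y$ with $\lip F<\Lip F$ on a set of positive
measure.

\runin{The plan of the construction.}

We construct compact sets $S=K_0\supset K_1\supset\cdots$, Lipschitz maps
$F_0=0$ and $F_n=F_{n-1}+G_n$ from $X$ to $Y$, and numbers $\rho_1=1$ and
$\rho_{n+1}\le\rho_n/2$, such that
\begin{gather}
\label{Gn}
G_n\text{ is $4$-Lipschitz}\,,\qquad \sup\|G_n\|\le\beta\rho_n/2\,,\\
\label{Fn}
\|F_n(z)-F_n(z')\|\le\beta\,d(z,z')\quad
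\text{if }z\in K_n,\ d(z,z')\le\rho_{n+1}\,.
\end{gather}

The steps are grouped in consecutive blocks. If the $m$-th block has $N$
steps, put
$$
\Lambda=\frac\delta8\Big(\frac N{8C_0}\Big)^{1/Q}\,,\qquad
\lambda=\frac3\Lambda\,.
$$
By (\ref{growth}), we can choose $N\ge4$ so that $\Lambda\ge4$ and
\begin{equation}
\label{budget}
M\lambda\,(b_N(Y,k)+2)\le2^{-m-1}\beta\,.
\end{equation}
Fix a $k$-bush $\K_0,\ldots,\K_N$ of size at most $b_N(Y,k)+1$.

Suppose that this block begins after step $n_0$. For $0\le j\le N$ and
$n=n_0+j$, we require that $F_n$ be differentiable at every point of
$K_n$. We also require that $K_n$ be a disjoint union of finitely many
compact {\em pieces}, each with a {\em label} $A\in\K_j$, such that on
each piece
\begin{equation}
\label{label}
\|DF_n-DF_{n_0}-\lambda A\|\le j\lambda/N\,.
\end{equation}
For $j=0$ there is one piece, with label $0$. Summing over the blocks and
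using (\ref{budget}), we see that these requirements imply
\begin{equation}
\label{smalllip}
\Lip F_n\le M\|DF_n\|\le\beta/2\quad\text{on }K_n\,.
\end{equation}

Each step will produce finitely many {\em marked balls}, each paired with
a {\em witness ball} which meets $K_n$ in positive measure. At step $n$ we
remove from $K_{n-1}$ a set of measure less than $\eps_n$. Here $\eps_n>0$
is at most $2^{-n}\mu(S)/10$, and at most $2^{-n}\mu(K_i\cap B)$ for every
witness ball $B$ of every step $i<n$. Consequently $K=\bigcap K_n$ meets
all witness balls, and $\mu(K)\ge\frac9{10}\mu(S)$.

\runin{The inductive step.}

Let $n=n_0+j$, where $1\le j\le N$. Let $W$ be the set of points of
$K_{n-1}$ which lie in no marked ball of the current block. Consider a
density point $x$ of $W$ at which Lemma \ref{weakspots}(b) applies. For
$y$, $r$, $f$ as in that lemma, put
$$
E=\{z\in S\cap B(x,\Lambda r):\Lip f(z)>1/\Lambda\}\,,
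$$
so that $\mu(E)\le\Lambda\eps\,\mu(B(x,r))$. Since $y\in S$,
(\ref{exponent}) bounds $\mu(B(y,\delta r/8))$ below by a fixed multiple
of $\mu(B(x,2r))$. So if $\eps$ is small enough, then:
\begin{enumerate}
\item[(i)] $r\le\beta\rho_n/2$, $\Lambda r\le\min(r_0,1)$, and
$B(x,\Lambda r)$ meets only one piece of $K_{n-1}$;
\item[(ii)] $\mu(W\cap B(x,\delta r/8))\ge\frac12\mu(B(x,\delta r/8))$;
\item[(iii)] $\mu(E)<\mu(K_{n-1}\cap B(y,\delta r/8))$;
\item[(iv)] $\mu(E)\le\frac12\eps_n\,\mu(B(x,r))/\mu(S')$, where $S'$ is
the closed $1$-neighborhood of $S$.
\end{enumerate}
By Vitali's theorem, there are finitely many such data
$(x_i,y_i,r_i,f_i,E_i)$ for which the balls $B(x_i,\Lambda r_i)$ are
disjoint and cover at least half of $W$ in measure. The marked balls of
this step are the balls $B(x_i,\delta r_i/8)$, and the witness balls are
the balls $B(y_i,\delta r_i/8)$. By (ii), (\ref{exponent}) and the choice
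of $\Lambda$,
\begin{equation}
\label{seen}
\sum_i\mu(W\cap B(x_i,\delta r_i/8))
\ge\frac4N\sum_i\mu(B(x_i,\Lambda r_i))\ge\frac2N\,\mu(W)\,.
\end{equation}

Define
$$
h_i(z)=\min\Big\{1,\Big(2-\frac{2d(z,x_i)}{\Lambda r_i}\Big)_+\Big\}
\cdot\min\{|f_i(z)-f_i(x_i)|,\,\delta r_i\}\,.
$$
This function is $2$-Lipschitz, is bounded by $r_i$, and vanishes off
$B(x_i,\Lambda r_i)$. It is at most $\delta r_i/8$ on the marked ball and
at least $7\delta r_i/8$ on the witness ball. Moreover
$\Lip h_i\le\Lip f_i+2/\Lambda$, so Lemma \ref{weakspots}(a) gives
$|Dh_i|\le\lambda$ almost everywhere on
$(S\cap B(x_i,\Lambda r_i))\setminus E_i$.

Let $A_i\in\K_{j-1}$ be the label of the piece containing $x_i$, and let
$v_i$ be the unit vector which the bush associates with $A_i$. Put
$$
G_n=\sum_ih_iv_i\,.
$$
Then (\ref{Gn}) holds.

Remove the sets $E_i$ from $K_{n-1}$, together with the null set where
some $h_i$ is not differentiable. By (iv) we lose measure at most
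$\eps_n/2$, and by (iii) each new witness ball retains positive measure.
Divide what remains in $B(x_i,\Lambda r_i)$ into finitely many measurable
sets, on each of which $Dh_i/\lambda$ is within $1/N$ of a constant
$\theta$ with $|\theta|\le1$. Give such a set the label
$A_i+\theta\otimes v_i\in\K_j$. Outside the balls keep the old labels,
which is allowed since $\K_{j-1}\subset\K_j$. Then (\ref{label}) holds,
and hence so does (\ref{smalllip}).

Finally we make two further removals, of measure so small that the total
loss is less than $\eps_n$ and the new witness balls still have positive
measure. First, pass to compact subsets of the labelled sets. Second, note
that by (\ref{smalllip}) the closed sets
$$
\{z:\|F_n(z)-F_n(z')\|\le\beta\,d(z,z')\text{ for all }z'\in B(z,\rho)\}
$$
exhaust the remaining set as $\rho\to0$. Intersect with the one for which
$\rho=\rho_{n+1}$ is sufficiently small, and less than $\rho_n/2$ and all
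the numbers $r_i/2$. This defines $K_n$ and gives (\ref{Fn}).

\runin{The limit map.}

By (\ref{Gn}), the maps $F_n$ converge uniformly to a bounded map, whose
restriction to $K$ we call $F$, and $\|F-F_n\|\le\beta\rho_{n+1}$.
Together with (\ref{Fn}), this gives
\begin{equation}
\label{lower}
\lip F\le3\beta\quad\text{on }K\,.
\end{equation}
If $z,z'\in K$ and $\rho_{n+1}\le d(z,z')\le\rho_n$, then (\ref{Fn}) for
$n-1$ gives
\begin{equation}
\label{onescale}
\|F(z)-F(z')-(G_n(z)-G_n(z'))\|\le3\beta\,d(z,z')\,.
\end{equation}
Hence $F$ is Lipschitz.

Let $z\in K$ lie in the $i$-th marked ball of step $n$, and choose
$z'\in K$ in the corresponding witness ball. Then
$\frac34r_i\le d(z,z')\le\frac54r_i$, so (\ref{onescale}) applies. Also
$\|G_n(z)-G_n(z')\|\ge\frac34\delta r_i\ge12\beta\,d(z,z')$. Therefore
\begin{equation}
\label{upper}
\|F(z)-F(z')\|\ge9\beta\,d(z,z')\,.
\end{equation}
By (\ref{seen}), the marked balls of any one block cover all of $K$ except
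for a set of measure at most $(1-2/N)^N\mu(S)\le e^{-2}\mu(S)$. So the
points of $K$ which lie in marked balls of infinitely many blocks form a
set of positive measure. On this set $\Lip F\ge9\beta$, by (\ref{upper}).

On the other hand, $F$ is differentiable almost everywhere on $K$, by
(D2). Let $\{y_i^*\}$ be unit functionals which norm the closed span of
$F(K)$. At a point of differentiability $z$, the number $\Lip F(z)$ is the
supremum of $\|DF(z)a\|$ over the limit points $a$ of
$(\varphi(z')-\varphi(z))/d(z',z)$ as $z'\to z$ in $K$. It therefore
equals $\sup_i\Lip(y_i^*\circ F)(z)$. By (D3) and (\ref{lower}), this is
at most $3\beta$ almost everywhere. The contradiction proves Theorem
\ref{positive}.
\qed

\section{Unions of planes with shortcuts}
\label{secspace}

We now construct the space in Theorem \ref{negative}. From here on,
$\R^k$, $\R^D$, their products and their quotient tori carry the sup norm,
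denoted $|\cdot|$. The letter $C$ stands for constants which do not depend
on $n$.

\runin{The construction.}

Let $T=\R^k/\Z^k$. A {\em slope} is one of the $2kD$ maps
$\Theta=\pm e_j^*\otimes e_i:\R^k\to\R^D$. Put $r_1=1$. Given $r_n$ with
$1/r_n\in\Z$, let
$$
\eta_n=\tfrac18n^{-1/D}\,,\qquad a_n=\eta_nr_n\,,\qquad t_n=2^{-n}a_n\,,
$$
and choose $s_n\le2^{-n}t_n$ such that $r_n/s_n$ is an even integer.

Let $H_n=\R^D/r_n\Z^D$. A {\em sheet} of generation $n$ is a graph
$$
\{(x,\Theta x+c):x\in T\}\subset T\times H_n\,,
$$
where $\Theta$ is a slope and $c\in s_n\Z^D/r_n\Z^D$. Let $\Omega_n$ be
the finite set of these sheets, with the uniform probability measure. Let
$Z_n$ be their union, and $\mu_n$ the average of the Lebesgue measures on
them. Counting the sheets which meet a ball gives
\begin{equation}
\label{volume}
\mu_n(B(w,\rho))\asymp\rho^k\min\{1,\max(\rho,s_n)/r_n\}^D\,,
\qquad w\in Z_n,\ \rho\le1\,,
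\end{equation}
with constants independent of $n$.

Distinct sheets meet in null sets. We can therefore choose $r_{n+1}\le s_n$,
with $1/r_{n+1}\in\Z$, so that the set of points of $Z_n$ which are within
distance $n^2r_{n+1}$ of two different sheets has $\mu_n$-measure at most
$2^{-n}$. This completes the choice of the scales.

Let $\Omega=\prod_n\Omega_n$. To $(x,\omega)\in T\times\Omega$, with
$\omega_n=(\Theta_n,c_n)$, associate the point
$$
z=(x,y_1,y_2,\ldots)\in T\times\prod_nH_n\,,\qquad y_n=\Theta_nx+c_n\,.
$$
Let $X$ be the set of these points, and $\mu$ the image of the product
probability measure. The map $(x,\omega)\mapsto z$ is injective off a null
set, and we use $(x,\omega)$ as coordinates on $X$. We write $\omega_{<n}$
for $(\omega_1,\ldots,\omega_{n-1})$.

Let $p_n=(r_n/2)e_1\in H_n$. Adding an edge of length $a_n$ from $0$ to
$p_n$ gives the metric
$$
d_n(y,y')=\min\{|y-y'|,\ |y|+a_n+|y'-p_n|,\ |y-p_n|+a_n+|y'|\}
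$$
on $H_n$. Define two metrics on $X$ by
\begin{align*}
\hat d(z,z')&=\max\{|x-x'|,\ \sup\nolimits_n|y_n-y_n'|\}\,,\\
d(z,z')&=\max\{|x-x'|,\ \sup\nolimits_nd_n(y_n,y_n')\}\,.
\end{align*}
Then $d\le\hat d$, and both induce the same compact topology. The space in
Theorem \ref{negative} is $(X,d,\mu)$. Its charts are local lifts to
$\R^k$ of the projection $z\mapsto x$. Derivatives with respect to them
are unique, because $x\mapsto(x,\omega)$ is an isometric embedding of $T$
for each $\omega$.

Let $\iota_n:X\to X$ add $p_n$ to $y_n$ and fix the other coordinates.
Since $p_n\in s_n\Z^D$, this is a well defined, measure preserving
$\hat d$-isometry.

\begin{lemma}
\label{badmap}
For $p>D$, the map $F(z)=(\eta_n|y_n|)_{n\ge1}$ from $(X,d)$ to $\ell_p$
is Lipschitz, and is differentiable only on a null set.
\end{lemma}

\begin{proof}
Let $\rho=d(z,z')$. If $a_n>\rho$, then $|y_n-y_n'|\le\rho$, and the
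$n$-th coordinate of $F$ changes by at most $\eta_n\rho$. If $a_n\le\rho$,
it changes by at most $a_n$, and these numbers sum to at most $2\rho$.
Since $\sum\eta_n^p<\infty$, the map is Lipschitz.

For fixed $x$, the events $|y_n|\le a_n$ are independent and have
probability at least $\eta_n^D$. As $\sum\eta_n^D=\infty$, almost surely
infinitely many occur. When one occurs, $z$ and $\iota_nz$ have the same
projection to $T$, and
$$
d(z,\iota_nz)\le3a_n\,,\qquad
\|F(z)-F(\iota_nz)\|\ge\eta_n(r_n/2-2a_n)\ge a_n/4\,.\qedhere
$$
\end{proof}

\runin{Differentiability before the shortcuts are added.}

Write $\hat B$ for $\hat d$-balls. Call $z=(x,\omega)$ {\em typical} if
$(x,y_j)$ lies on only one sheet for every $j$, and is at distance more
than $j^2r_{j+1}$ from all other sheets for all large $j$. By the
Borel--Cantelli lemma, almost every point is typical. If $z$ is typical,
$\rho$ is sufficiently small, and $r_{n+1}\le\rho\le(n-1)^2r_n$, then
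\begin{equation}
\label{balls}
\hat B(z,\rho)=\{(x',\omega'):\omega'_{<n}=\omega_{<n},\
|(x',y_n')-(x,y_n)|\le\rho\}\,.
\end{equation}
Indeed, for $j<n$ the ball meets no sheet of generation $j$ other than
$\omega_j$, and along $\omega_j$ we have $|y_j-y_j'|\le|x-x'|$. For $j>n$,
the diameter of $H_j$ is at most $\rho$.

Given a small $\rho$, choose $n$ with $nr_{n+1}<\rho\le(n-1)r_n$. For any
fixed $L\ge1$, the formula (\ref{balls}) then holds with this $n$ for all
radii between $\rho/L$ and $L\rho$, once $\rho$ is small enough. With
(\ref{volume}), this shows that $\mu$ is pointwise doubling almost
everywhere with respect to $\hat d$. So the Lebesgue differentiation
theorem holds for $\hat d$-balls.

For the remainder of the paper, $Y$ has the RNP and $f:(X,\hat d)\to Y$ is
$1$-Lipschitz. For each $\omega$, the map $x\mapsto f(x,\omega)$ is
differentiable almost everywhere \cite[Chapter 6]{BL00}. Let $Df$ be its
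derivative. Let $f_n(x,\omega)$ be the average of $f$ over
$\omega_{n+1},\omega_{n+2},\ldots$. Then $\|f-f_n\|\le r_{n+1}/2$ for
$n\ge1$, and $Df_n$ is the corresponding average of $Df$. For fixed
$\omega_{<n}$, the map $f_n$ is a $1$-Lipschitz function of
$(x,y_n)\in Z_n$.

\begin{proposition}
\label{hatdiff}
For almost every $z\in X$,
$$
f(z')=f(z)+Df(z)(x'-x)+o(\hat d(z,z'))\,.
$$
\end{proposition}

\begin{proof}
Let $z$ be a typical Lebesgue point of $Df$. Let $z'\to z$ along a
sequence, put $\rho=\hat d(z,z')$, and choose $n$ with
$nr_{n+1}<\rho\le(n-1)r_n$. By (\ref{balls}), $\omega'_{<n}=\omega_{<n}$.
Since $\|f-f_n\|=o(\rho)$, it suffices to prove the estimate for $f_n$.

Lift $f_n$, with $\omega_{<n}$ fixed, to the preimage of $Z_n$ in
$\R^{k+D}$. This preimage is the dilate by $s_n$ of the fixed union of
planes considered in the appendix. Let $g$ be the composition of
$f_n-Df(z)x$ with a unit functional which norms its increment from $z$ to
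$z'$. The functions $g$ are uniformly Lipschitz. By (\ref{balls}) and
(\ref{volume}), for each fixed $L$ the average of $|Dg|$ over the ball of
radius $L\rho$ is at most
$$
C\avg_{\hat B(z,L\rho)}\|Df-Df(z)\|\,,
$$
which tends to $0$. By Lemma \ref{flat}, the increment of $g$ is
$o(\rho)$.
\end{proof}

\section{Vertical derivatives}

Assume in addition that $Y$ is $k$-convex with exponent $q<D$. We will
show that $f$ varies little in the directions of the tori $H_n$, and
deduce that Proposition \ref{hatdiff} remains true with $d$ in place of
$\hat d$.

\runin{Smoothing.}

Fix smooth probability densities supported in the unit balls of $\R^k$
and $\R^D$. Let $g_n$ be obtained by mollifying $f_n$ in the variable $x$
at scale $t_{n+1}$, with $\omega$ fixed. Then $\|g_n-f\|\le s_n$ for
$n\ge1$.

Fix $n\ge1$ and $\omega_{<n}$. For each slope $\Theta$, extend $g_n$ from
the sheets of slope $\Theta$ to $T\times H_n$ by rounding:
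$$
h_\Theta(x,y)=g_n(x,\omega_{<n},(\Theta,c))\quad\text{if}\quad
y-\Theta x-c\in[0,s_n)^D\,.
$$
For every point $z'$ with $\omega'_{<n}=\omega_{<n}$ we have
\begin{equation}
\label{close}
\|h_\Theta(x,y)-f(z')\|\le|(x,y)-(x',y_n')|+2s_n\,.
\end{equation}
In particular $\|h_\Theta-h_{\Theta'}\|\le Cs_n$ for any two slopes.

Let $u_\Theta$ be the mollification of $h_\Theta$ at scale $t_n$ by the
product of the two densities, and let $u_n$ be the mean of the $u_\Theta$
over all slopes. By (\ref{close}), $u_n$ is within $Ct_n$ of $f$ at the
points of $Z_n$, and
\begin{equation}
\label{grad}
\|\nabla u_\Theta\|\le C\,,\qquad
\|\nabla u_\Theta-\nabla u_n\|\le Cs_n/t_n\le C2^{-n}\,.
\end{equation}
Put $A_n=\partial_xu_n\in\Hom(\R^k,Y)$ and
$B_n=\partial_yu_n\in\Hom(\R^D,Y)$. These are functions of
$(x,\omega_{<n},y)$. We write $\E$ for the average over all variables on
which a function depends.

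\begin{lemma}
\label{vertical}
$\sum_n\E\|B_n\|^q<\infty$.
\end{lemma}

\begin{proof}
Being convex and bounded on bounded sets, $\Phi$ is Lipschitz on bounded
sets. The numbers $\mathcal E_n=\E\,\Phi(Dg_n)$ are bounded.

Along each plane of slope $\Theta$, the map $h_\Theta$ is a translate of
$g_n$ on one sheet. So $\partial_xu_\Theta+\partial_yu_\Theta\circ\Theta$
is the mollification of $Dg_n$, extended by rounding. By Jensen's
inequality and (\ref{grad}),
\begin{equation}
\label{up}
\E\avg_\Theta\Phi(A_n+B_n\Theta)\le\mathcal E_n+C2^{-n}\,.
\end{equation}
For $\Theta=\pm e_j^*\otimes e_i$ we have
$B_n\Theta=\pm e_j^*\otimes B_ne_i$. Applying (\ref{convex}) for each $i$
gives, for some $c'>0$,
\begin{equation}
\label{gain}
\avg_\Theta\Phi(A_n+B_n\Theta)\ge\Phi(A_n)+c'\|B_n\|^q\,.
\end{equation}

The average of $u_n$ over $y$ is obtained by mollifying $f_{n-1}$ in $x$,
first at scale $t_{n+1}$ and then at scale $t_n$. The first operation
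changes $f_{n-1}$ by at most $t_{n+1}\le s_n$. Hence
$\|\avg_yA_n-Dg_{n-1}\|\le Cs_n/t_n$, and Jensen's inequality gives
\begin{equation}
\label{down}
\E\,\Phi(A_n)\ge\mathcal E_{n-1}-C2^{-n}\,.
\end{equation}
Combining (\ref{up}), (\ref{gain}) and (\ref{down}), we get
$c'\,\E\|B_n\|^q\le\mathcal E_n-\mathcal E_{n-1}+C2^{-n}$. Now sum over
$n$.
\end{proof}

\runin{The shortcuts are invisible.}

Define
$$
J_n(z)=\frac{\|f(\iota_nz)-f(z)\|}{a_n+\dist(y_n,\{0,p_n\})}\,,
$$
where the distance is measured in the original metric of $H_n$.

\begin{lemma}
\label{hardy}
$\sum_n\int_XJ_n^q\,d\mu<\infty$.
\end{lemma}

\begin{proof}
Fix $(x,\omega_{<n})$, and put $w(y)=\|u_n(x,y+p_n)-u_n(x,y)\|$. Then
$|\nabla w(y)|\le C(\|B_n(y)\|+\|B_n(y+p_n)\|)$. Integrating $B_n$ along
segments shows that $\avg_yw^q\le r_n^q\avg_y\|B_n\|^q$. Since $q<D$,
Hardy's inequality in $\R^D$ applies to $w$ times a cutoff function at
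scale $r_n$, centered at $0$ or at $p_n$. It gives
$$
\avg_y\frac{w(y)^q}{\dist(y,\{0,p_n\})^q}
\le C\avg_y\big(|\nabla w|^q+r_n^{-q}w^q\big)\le C\avg_y\|B_n\|^q\,.
$$
For $y\in y_n+[0,s_n)^D$ we have
$$
J_n(z)\le\frac{C(w(y)+t_n)}{a_n+\dist(y,\{0,p_n\})}\,.
$$
For fixed $x$ and $\Theta_n$, these cubes tile $H_n$ as $c_n$ varies.
Therefore $\int J_n^q\,d\mu\le C\,\E\|B_n\|^q+C2^{-nq}$, and we conclude
by Lemma \ref{vertical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
Let $f:(X,d)\to Y$ be $1$-Lipschitz. It is then $1$-Lipschitz for
$\hat d$ as well. By Lemma \ref{hardy}, the functions
$I_m=\sum_{n\ge m}J_n^q$ are integrable. Let $z$ be a typical point which
satisfies Proposition \ref{hatdiff}, is a Lebesgue point of every $I_m$,
and has $I_1(z)<\infty$. Almost every point is of this kind. We show that
$f$ is differentiable at $z$ with respect to $d$.

Let $z'\to z$ along a sequence, and put $\rho=d(z,z')$. For the terms with
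$\hat d(z,z')=\rho$, Proposition \ref{hatdiff} gives the required
estimate. For the others, let $n$ be the least index with
$|y_n-y_n'|>\rho$. Then $d_n(y_n,y_n')$ is realized by the shortcut, so
\begin{equation}
\label{short}
a_n+\dist(y_n,\{0,p_n\})\le\rho<r_n/2\,,\qquad |y_n-(y_n'+p_n)|\le\rho\,.
\end{equation}
In particular $n\to\infty$ and $r_{n+1}=o(\rho)$. The point
$z''=\iota_nz'$ lies in $\hat B(z,\rho)$ and has the same projection to
$T$ as $z'$. By Proposition \ref{hatdiff}, it remains to prove that the
map $\Delta=f\circ\iota_n-f$ satisfies $\Delta(z'')=o(\rho)$.

Suppose that $\|\Delta(z'')\|\ge\eps\rho$ along a subsequence, where
$0<\eps<1$. Since $\Delta$ is $2$-Lipschitz for $\hat d$, we have
$\|\Delta\|\ge\eps\rho/2$ on $\hat B(z'',\eps\rho/4)$. By (\ref{short}),
$J_n\ge\eps/6$ on this ball. For large $n$, the ball contains all points
which share $\omega_{<n}$ with $z''$ and whose coordinates $(x,y_n)$ are
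within $\eps\rho/4$ of those of $z''$. By (\ref{balls}) and
(\ref{volume}), it occupies a fraction of $\hat B(z,2\rho)$ which is
bounded below in terms of $\eps$. So there is $c(\eps)>0$ such that, for
each $m$,
$$
c(\eps)\le\limsup\avg_{\hat B(z,2\rho)}J_n^q
\le\lim\avg_{\hat B(z,2\rho)}I_m=I_m(z)\,.
$$
This is impossible, because $I_m(z)\to0$. Thus $(X,d,\mu)$ is a
$Y$-differentiability space of analytic dimension $k$. As $D\ge3$, this
applies to $Y=\R$.

Finally, suppose that a compact set $E\subset X$ of positive measure is
carried onto a subset of a PI space by a bi-Lipschitz map which preserves
null sets in both directions. By the theorem of Cheeger and Kleiner
\cite{CK09} and (D2), $E$ is an $\ell_p$-differentiability space for
$p=D+1$, with charts given by $z\mapsto x$. So the restriction to $E$ of
the map $F$ of Lemma \ref{badmap} is differentiable almost everywhere. By
(D1), $F$ itself is differentiable at almost every point of $E$, contrary
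to that lemma. Hence $X$ is purely PI unrectifiable.
\end{proof}

\section*{Appendix. Lipschitz functions on a periodic union of planes}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Let $Z\subset\R^{k+D}$ be the union of the planes $y=\Theta x+c$, where
$\Theta$ is a slope and $c\in\Z^D$. Let $\nu$ be the sum of the Lebesgue
measures on these planes. For a Lipschitz function $g$ on $Z$, let $Dg$ be
its derivative along the planes.

\begin{lemma}
\label{flat}
Let $g_i:Z\to\R$ be uniformly Lipschitz, let $w_i\in Z$, and let
$\rho_i>0$. Suppose that for every $L\ge1$, the $\nu$-average of $|Dg_i|$
over $B(w_i,L\rho_i)$ tends to $0$. Then the oscillation of $g_i$ on
$Z\cap B(w_i,\rho_i)$ is $o(\rho_i)$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence of any given subsequence.
Since $Z$ is invariant under $\Z^{k+D}$, we may assume that
$w_i\to w_\infty$. Extend the $g_i$ to uniformly Lipschitz functions on
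$\R^{k+D}$. We may assume that the functions
$\tilde g_i(w)=(g_i(w_i+\rho_iw)-g_i(w_i))/\rho_i$ converge locally
uniformly to a function $g$, and that $\rho_i\to\rho\in[0,\infty]$. Put
$\tilde Z_i=(Z-w_i)/\rho_i$.

Suppose that $\rho=\infty$. For each $\Theta$, the normalized measures on
the planes of slope $\Theta$ in $\tilde Z_i$ converge weakly to Lebesgue
measure. Integrating by parts along these planes, we find that the
distributional derivative of $g$ vanishes in every direction
$(e,\Theta e)$. These directions span $\R^{k+D}$, so $g=0$.

Suppose that $\rho<\infty$. After passing to a subsequence, $\tilde Z_i$
converges to a locally finite union $\tilde Z$ of planes, which contains
$0$, and $g$ is constant on each of these planes. It remains to check that
$\tilde Z$ is connected, for then $g=0$ on $\tilde Z$.

If $\rho>0$, then $\tilde Z$ is similar to $Z$. All planes with a given
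$c$ pass through $(0,c)$, and the planes $y=x_1e_j+c$ and
$y=-x_1e_j+c+e_j$ meet where $x_1=\frac12$. So $Z$ is connected.

If $\rho=0$, then every plane which contributes to $\tilde Z$ passes
through $w_\infty$. For two intersecting planes $P$ and $P'$, we have
$\dist(w,P\cap P')\le C(\dist(w,P)+\dist(w,P'))$ for all $w$. Taking
$w=w_i$ shows that any two planes of $\tilde Z$ meet.
\end{proof}

\end{document}
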